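\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.2cm]{geometry}

\newtheorem{theo}{Theorem}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rmqs}[theo]{Remarks}
\newenvironment{preuve}{\noindent{\it Proof. --- }}{\hfill\rule{1.3mm}{2mm}\par\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\eps}{\varepsilon}

\title{Sharp Sobolev inequalities from logarithmic Sobolev inequalities, and Yamabe invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For any Dirichlet form, the Euclidean logarithmic Sobolev inequality implies the Sobolev inequality, and a whole family of Gagliardo-Nirenberg inequalities, with no loss in the constants. The proof rests on a Laplace transform and a one-dimensional transport. On a Riemannian manifold it bounds the Yamabe constant from below by an average of Perelman's entropy over all scales. We deduce that the Yamabe invariant of a closed simply connected manifold of dimension $n\geq5$ either vanishes or is at least $(2/5)^{2/n}$ times that of the sphere. We also show that $\Sp^2\times\Sp^2$ and $\CP^2\#\overline{\CP}{}^2$ have a strictly larger Yamabe invariant than $\CP^2$.
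\end{abstract}

\section{Introduction}

In $\R^d$, the logarithmic Sobolev inequality of Gross~\cite{Gro75} may be written
\begin{equation}\label{eq-lsi}
\int|\nabla f|^2dx\geq\frac{\pi de}{2}\exp\Big(\frac2d\int f^2\log f^2dx\Big),\qquad\int f^2dx=1,
\end{equation}
and Gaussian functions are extremal. For $d>2$, the Sobolev inequality of Aubin and Talenti~\cite{Aub76,Tal76} reads
\begin{equation}\label{eq-sob}
\int|\nabla f|^2dx\geq S_d\,\|f\|_{2d/(d-2)}^2,\qquad S_d=\pi d(d-2)\Big(\frac{\Gamma(d/2)}{\Gamma(d)}\Big)^{2/d},
\end{equation}
and its extremal functions are powers of Cauchy densities. Del Pino and Dolbeault~\cite{DD02} joined the two by a family of optimal Gagliardo-Nirenberg inequalities.

Up to constants, these inequalities are all equivalent in very general settings~\cite{BCLS95}. With optimal constants the situation looks different. Inequality~\eqref{eq-lsi} tensorizes and follows from linear semigroups, so its best constant is known on many spaces. Inequality~\eqref{eq-sob} usually calls for symmetrization, optimal transport or nonlinear flows, and the truncation arguments which lead to it from~\eqref{eq-lsi} spoil the constant. For instance Bakry, Gentil and Scheffer~\cite{BGS20} obtain optimal Beckner inequalities for the Cauchy distributions and for the sphere, but the Sobolev inequality that they extract from them is not optimal.

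We show that no loss is necessary. Let $\E$ be any Dirichlet form on any measure space. Then
\[
\E(f)\geq\Theta^{2/d}\,\frac{\pi de}{2}\exp\Big(\frac2d\int f^2\log f^2\Big)\ \ \text{when }\|f\|_2=1
\quad\Longrightarrow\quad
\E(f)\geq\Theta^{2/d}S_d\|f\|^2_{2d/(d-2)},
\]
and the optimal Gagliardo-Nirenberg inequalities between the two follow as well. Neither curvature, nor locality, nor the existence of extremal functions is assumed. The full statement, Theorem~\ref{thm-main}, is more precise. The logarithmic Sobolev constant may depend on the scale, and $\log\Theta$ is then replaced by the value of a one-dimensional variational problem, which is in general larger than the worst constant.

The form may also carry a potential $V$, which reappears in the Sobolev inequality multiplied by $\frac{d-2}{d-1}$. On a manifold with scalar curvature $R$, this factor turns the potential $R/4$ of Perelman's entropy~\cite{Per02} into the potential of the conformal Laplacian. We use this to estimate the Yamabe invariant $\sigma(M)$. If $M$ is closed and simply connected of dimension $n\geq5$, we prove that
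\begin{equation}\label{eq-intro-sc}
\sigma(M)=0\qquad\text{or}\qquad(2/5)^{2/n}\,\sigma(\Sp^n)\leq\sigma(M)\leq\sigma(\Sp^n).
\end{equation}
In dimension four, where $\sigma(\CP^2)=\frac{\sqrt3}2\sigma(\Sp^4)$ by a theorem of LeBrun~\cite{LeB97}, we prove that
\begin{equation}\label{eq-intro-4}
\sigma(\Sp^2\times\Sp^2),\ \ \sigma(\CP^2\#\overline{\CP}{}^2)\ >\ 0.9\,\sigma(\Sp^4)\ >\ \sigma(\CP^2).
\end{equation}
Thus blowing up a point of the projective plane strictly increases its Yamabe invariant.

\medskip

The closest earlier work is that of Case~\cite{Cas15}. On a closed manifold, he defined weighted Yamabe constants which interpolate between the Yamabe constant and Perelman's entropy. He compared two of them whose parameters differ by one, by using an extremal function of one problem as a test function for the next. Iterating this comparison and passing to the limit leads, for closed manifolds, to the second bound in~\eqref{eq-yamabe} below, so that bound should be credited to him in that setting. As far as we know, the statement for general Dirichlet forms, the scale-dependent bound (which~\eqref{eq-intro-4} requires) and the applications are new. Sobolev inequalities with non-optimal constants were derived from Perelman's entropy in~\cite{Zha07,Ye15,LW20}. Our use of a monotone map follows the transport proofs of~\cite{CNV04}, but here only an auxiliary real parameter is transported.

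As for~\eqref{eq-intro-sc}, Petean~\cite{Pet00} proved that $\sigma(M)\geq0$. Ammann, Dahl and Humbert~\cite{ADH13a} proved that $\sigma(M)$ is $0$ or at least some $\eps_n>0$. They made $\eps_n$ explicit for $n=5$ and $n=6$, with the values $45.1$ and $49.9$~\cite{ADH15}, and in higher dimensions for $2$-connected manifolds~\cite{ADH13b}. For $n=5$ and $n=6$, \eqref{eq-intro-sc} gives $54.7$ and $70.9$. As for~\eqref{eq-intro-4}, the question reduces to the Yamabe constant of $\Sp^2\times\R^2$. It is at most about $0.965\,\sigma(\Sp^4)$~\cite{AFP07}. The lower bounds known to us come from isoperimetric comparisons, starting with $0.68\,\sigma(\Sp^4)$ in~\cite{PR11}, and do not reach $\sigma(\CP^2)$.

\medskip

Section~\ref{sec-gen} introduces the entropy profile and the exponential lift of a function. Section~\ref{sec-main} contains the transport argument and the main theorem. In Section~\ref{sec-yam} we pass to Yamabe constants and prove~\eqref{eq-intro-4}. Section~\ref{sec-sc} is devoted to surgery and to~\eqref{eq-intro-sc}.

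\bigskip

\noindent{\bf Notations:} $\Gamma$ is Euler's function, and $\gamma_k(ds)=s^{k-1}e^{-s}ds/\Gamma(k)$ is the Gamma distribution on $(0,\infty)$. The dimension $d>0$ is a real parameter in Sections~\ref{sec-gen} and~\ref{sec-main}. Manifolds have dimension $n$, and $\Sp^b$ is the round sphere of radius one.

\section{General properties of the entropy profile}\label{sec-gen}

\subsection{Definitions}

Let $\mu$ be a $\sigma$-finite measure on a standard Borel space, $\E$ a symmetric Dirichlet form on $L^2(\mu)$, and $V$ a measurable function of any sign. We fix a class $\A\neq\{0\}$ of bounded functions in the domain of $\E$. We assume that every $f\in\A$ vanishes outside a set of finite measure and satisfies $\int|V|f^2d\mu<\infty$, and that $\varphi(f)\in\A$ for every smooth $\varphi$ with $\varphi(0)=0$. On a manifold, $\A$ will be the class of compactly supported Lipschitz functions. We set
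\[
\Q(f)=\E(f)+\int Vf^2d\mu .
\]

\begin{defi}[Entropy profile]
For $\tau>0$, let
\[
w(\tau)=\inf\Big\{4\tau\Q(f)-\int f^2\log f^2d\mu-\frac d2\log(4\pi\tau)-d\ ;\ f\in\A,\ \int f^2d\mu=1\Big\},
\]
and let $\nu=\inf_{\tau>0}w(\tau)$.
\end{defi}

Optimizing in $\tau$, one sees that $\nu\geq\log\Theta$ is the same as
\begin{equation}\label{eq-lsi-theta}
\Q(f)\geq\Theta^{2/d}\,\frac{\pi de}{2}\exp\Big(\frac2d\int f^2\log f^2d\mu\Big),\qquad f\in\A,\ \ \int f^2d\mu=1 .
\end{equation}
In $\R^d$ with $V=0$ we have $w\equiv0$. We always assume that $\nu>-\infty$. Then $w(\tau)+\frac d2\log\tau$ is finite and concave, so $w$ is continuous. By homogeneity, every $F\in\A$ with $Z=\int F^2d\mu>0$ satisfies
\begin{equation}\label{eq-hom}
4\tau\Q(F)\geq\int F^2\log F^2d\mu+Z\Big(\frac d2\log(4\pi\tau)+d+w(\tau)-\log Z\Big).
\end{equation}

From now on $m$ is a real number with $m\geq d$ and $m>2$, and
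\[
k=m-\frac d2>1 .
\]
For $f\in\A$ we write
\[
\Q_m(f)=\E(f)+\frac{m-2}{m-1}\int Vf^2d\mu,\qquad A=\int|f|^{\frac{2m}{m-2}}d\mu,\qquad B=\int|f|^{\frac{2(m-1)}{m-2}}d\mu .
\]

\begin{defi}[The inequality $GN_m(\Theta)$]
We say that $GN_m(\Theta)$ holds if, for every nonzero $f\in\A$,
\[
\Q_m(f)\geq\Theta^{2/d}\,C_{d,m}\,A^{1-\frac2d}\Big(\frac AB\Big)^{\frac{2(m-d)}d},
\]
where
\[
C_{d,m}=\frac{\pi d(m-2)^2}{2(k-1)}\Big(\frac{\Gamma(k)}{\Gamma(m)}\Big)^{\frac2d}\Big(\frac{m-1}{k-1}\Big)^{\frac{2(m-d)}d}.
\]
\end{defi}

Both sides are homogeneous of degree two in $f$. For $m=d$ we have $C_{d,d}=S_d$, and $GN_d$ is the Sobolev inequality.

\begin{defi}[Averaged entropy]
For $p<1$, let $H(p)=\xi-1-\log\xi$, where $\xi=2/(1-p)$. We set
\[
W_m=\inf_y\int_0^\infty\Big[H\big(sy'(s)\big)+w\big(e^{y(s)}\big)\Big]\gamma_{k-1}(ds),
\]
where $y$ runs over the $C^1$ functions on $(0,\infty)$ such that $sy'(s)<1$.
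\end{defi}

Since $H\geq0$, we have $\nu\leq W_m<\infty$. The function $H$ vanishes only at $p=-1$. A path $y$ which stays at the scale where $w$ is smallest therefore has a positive cost.

\subsection{The exponential lift}

A power of a Cauchy density is a mixture of Gaussian functions. The following construction imitates this decomposition for an arbitrary $f\in\A$. Let
\[
h=|f|^{-\frac2{m-2}}\in(0,\infty],\qquad F_\lambda=e^{-\lambda h/2},\quad\lambda>0 .
\]
Each $F_\lambda$ is a smooth function of $f$ which vanishes where $f=0$, so it belongs to $\A$.

\begin{lemma}[Energy of the lift]\label{lem-lift}
The function $\lambda\mapsto\lambda^{m-3}\Q(F_\lambda)$ is integrable on $(0,\infty)$, and
\[
\int_0^\infty\Q(F_\lambda)\,\lambda^{m-3}d\lambda\leq\frac{\Gamma(m)}{(m-2)^2}\,\Q_m(f).
\]
\end{lemma}

\begin{preuve}
For $u\in\R$, consider $\Phi(u):\lambda\mapsto\exp(-\frac\lambda2|u|^{-2/(m-2)})$ as a vector of $L^2(\lambda^{m-3}d\lambda)$. A direct computation gives
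\[
\|\Phi(u)\|^2=\Gamma(m-2)\,u^2,\qquad\|\Phi'(u)\|^2=L^2:=\frac{\Gamma(m)}{(m-2)^2}\quad(u\neq0).
\]
The first formula and Fubini's theorem show that the potential contributes exactly $\Gamma(m-2)\int Vf^2d\mu=L^2\frac{m-2}{m-1}\int Vf^2d\mu$.

The second formula shows that $\Phi$ is $L$-Lipschitz, with $\Phi(0)=0$. Let $(P_t)$ be the semigroup of $\E$. As $t\downarrow0$, the form $\E$ is the increasing limit of
\[
\E_t(g)=\frac1t\int g\,(g-P_tg)\,d\mu=\frac1{2t}\iint(g(x)-g(x'))^2P_t(x,dx')\mu(dx)+\frac1t\int g^2(1-P_t1)\,d\mu .
\]
From the last expression, $\int\E_t(F_\lambda)\lambda^{m-3}d\lambda\leq L^2\E_t(f)$. Monotone convergence concludes the proof.
\end{preuve}

\section{Optimal Sobolev and Gagliardo-Nirenberg inequalities}\label{sec-main}

\subsection{Transport of the Laplace variable}

We apply~\eqref{eq-hom} to each $F_\lambda$, at a scale $\tau$ which depends on $\lambda$. The right scale is read from a monotone map.

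\begin{prop}[Additive form]\label{prop-add}
For every nonzero $f\in\A$ and every $a>0$,
\begin{equation}\label{eq-add}
\frac{\Q_m(f)}{(m-2)^2a}+\frac{m-d}{m-1}\,B\geq\frac A{k-1}\big(k+\beta+W_m\big),\qquad\text{where }\ \beta=\log\frac{\Gamma(k)(\pi/a)^{d/2}}{\Gamma(m)A}.
\end{equation}
\end{prop}

\begin{preuve}
Let $Z(\lambda)=\int F_\lambda^2d\mu=\int e^{-\lambda h}d\mu$. Since $f$ is bounded and $\mu(f\neq0)<\infty$, the function $Z$ is smooth, positive and decreasing on $(0,\infty)$. It is bounded and decays exponentially at infinity. Moreover
\[
\int F_\lambda^2\log F_\lambda^2\,d\mu=\lambda Z'(\lambda),\qquad\int_0^\infty\lambda^{m-1}Z\,d\lambda=\Gamma(m)A,\qquad\int_0^\infty\lambda^{m-2}Z\,d\lambda=\Gamma(m-1)B .
\]
Let $\lambda\mapsto s(\lambda)$ be the increasing diffeomorphism of $(0,\infty)$ which carries the probability measure $\lambda^{m-1}Z\,d\lambda/(\Gamma(m)A)$ onto $\gamma_k$. With $\xi=\lambda s'/s>0$, this means that
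\begin{equation}\label{eq-ma}
\lambda^mZ=\frac{\Gamma(m)A}{\Gamma(k)}\,s^ke^{-s}\,\xi .
\end{equation}
We choose
\[
\tau=\frac s{4a\lambda^2}.
\]
Taking logarithms in~\eqref{eq-ma}, and recalling that $k=m-d/2$, we get
\[
\frac d2\log(4\pi\tau)-\log Z=s-\log\xi-(m-d)\log\frac s\lambda+\beta .
\]
We also have
\[
\frac{\lambda^mZ'}s=\Big(\frac{\lambda^mZ}s\Big)'+\frac{\lambda^{m-1}Z}s\,(\xi-m).
\]
Now write~\eqref{eq-hom} for $F_\lambda$ and this $\tau$, and multiply it by $\lambda^{m-1}/s$. The two identities give
\[
\frac{\lambda^{m-3}}a\Q(F_\lambda)-\Big(\frac{\lambda^mZ}s\Big)'\geq\frac{\lambda^{m-1}Z}s\Big[\xi-\log\xi+s+\beta+w(\tau)-(m-d)\Big(1+\log\frac s\lambda\Big)\Big].
\]
Regard $y=\log\tau$ as a function of $s$. Then $sy'(s)=1-2/\xi<1$, so that $\xi-\log\xi=1+H(sy'(s))$. Since $m\geq d$ and $1+\log(s/\lambda)\leq s/\lambda$, we arrive at
\begin{equation}\label{eq-point}
\frac{\lambda^{m-3}}a\Q(F_\lambda)+(m-d)\lambda^{m-2}Z-\Big(\frac{\lambda^mZ}s\Big)'\geq\frac{\lambda^{m-1}Z}s\Big[1+s+\beta+H\big(sy'(s)\big)+w\big(e^{y(s)}\big)\Big].
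\end{equation}

We integrate~\eqref{eq-point} over $(\eps,1/\eps)$ and let $\eps\to0$. The function $\lambda^mZ/s$ tends to $0$ at infinity. It also tends to $0$ at the origin. Indeed $Z$ is decreasing, so
\[
\frac{\lambda^mZ(\lambda)}m\leq\int_0^\lambda t^{m-1}Z(t)\,dt=\Gamma(m)A\,\gamma_k\big((0,s)\big)\leq Cs^k,
\]
and $k>1$. By Lemma~\ref{lem-lift}, the limit of the left-hand side is thus at most $\Gamma(m)$ times the left-hand side of~\eqref{eq-add}.

On the right-hand side the bracket is bounded from below, and the measure $\lambda^{m-1}Z\,d\lambda/s$ is carried onto $\frac{\Gamma(m)A}{k-1}\gamma_{k-1}$. As $\gamma_{k-1}$ has mean $k-1$, the limit is at least $\frac{\Gamma(m)A}{k-1}(k+\beta+W_m)$.
\end{preuve}

\begin{theo}[From logarithmic Sobolev to Sobolev inequalities]\label{thm-main}
Let $m\geq d$ and $m>2$. Then $GN_m(e^{W_m})$ holds. In particular, the logarithmic Sobolev inequality~\eqref{eq-lsi-theta} implies $GN_m(\Theta)$ with the same $\Theta$. For $d>2$ it implies
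\[
\E(f)+\frac{d-2}{d-1}\int Vf^2d\mu\geq\Theta^{2/d}S_d\,\|f\|^2_{2d/(d-2)},\qquad f\in\A .
\]
\end{theo}

\begin{preuve}
After multiplying $f$ by a constant, we may assume that $B/A=(m-1)/(k-1)$. Choose $a$ so that $\beta=-W_m$, that is
\[
a=\pi\Big(\frac{e^{W_m}\Gamma(k)}{\Gamma(m)A}\Big)^{2/d}.
\]
Since $k-(m-d)=d/2$, inequality~\eqref{eq-add} becomes $\Q_m(f)\geq\frac{d(m-2)^2}{2(k-1)}\,aA$. With our normalization of $B/A$, this is $GN_m(e^{W_m})$. The other claims follow from $W_m\geq\nu$.
\end{preuve}

\subsection{Optimality of the inequalities}

In $\R^d$, the function $f=(1+|x|^2)^{-(m-2)/2}$ satisfies
\[
A=\pi^{d/2}\frac{\Gamma(k)}{\Gamma(m)},\qquad\frac BA=\frac{m-1}{k-1},\qquad\int|\nabla f|^2dx=(m-2)^2(B-A)=\frac{d(m-2)^2}{2(k-1)}A .
\]
It therefore gives equality in $GN_m(1)$. Since $w\equiv0$ there, no constant in Theorem~\ref{thm-main} can be improved. In fact the family contains exactly the information of~\eqref{eq-lsi-theta}.

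\begin{cor}[Equivalence with the same constant]
Inequality~\eqref{eq-lsi-theta} holds if and only if $GN_m(\Theta)$ holds for all admissible $m$, and if and only if it holds along a sequence $m\to\infty$.
\end{cor}

\begin{preuve}
Only the passage to the limit remains to be done. Let $\int f^2d\mu=1$ and $J=\int f^2\log f^2d\mu$. As $m\to\infty$ we have $A=1+2J/m+o(1/m)$ and $B=1+J/m+o(1/m)$. Moreover $C_{d,m}\to\pi de/2$ and $\Q_m(f)\to\Q(f)$. Hence $GN_m(\Theta)$ tends to~\eqref{eq-lsi-theta}.
\end{preuve}

\begin{rmqs}~
\begin{itemize}
\item The Sobolev inequality alone does not imply~\eqref{eq-lsi-theta} with the same $\Theta$. On $\Sp^d$, $d\geq3$, with $V=d(d-1)/4$, it holds with $\Theta=1$, whereas $e^\nu<1$ by~\eqref{eq-stirling} below.
\item The Beckner inequalities of~\cite{BGS20} for the Cauchy distributions have~\eqref{eq-lsi} as a limit case. By Theorem~\ref{thm-main} they imply~\eqref{eq-sob}. By stereographic projection they also imply the Sobolev inequality on the sphere with its optimal constant.
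\item We do not know whether~\eqref{eq-lsi-theta} implies the optimal fractional Sobolev inequalities.
\end{itemize}
\end{rmqs}

\section{Perelman's entropy and Yamabe constants}\label{sec-yam}

\subsection{The general bound}

Let $(M,g)$ be a Riemannian manifold, not necessarily complete. We take for $d$ its dimension, for $\mu$ its volume measure $v_g$, and we set $\E(f)=\int|\nabla f|^2dv_g$ and $V=R/4$. Then $w=w_M$ and $\nu=\nu(M,g)$ are Perelman's entropies, and $\nu$ does not change when $g$ is rescaled. In dimension $n\geq3$, the Yamabe constant is
\[
Y(M,g)=\inf_{f\in\A\setminus\{0\}}\frac{\Y_g(f)}{\|f\|_{2n/(n-2)}^2},\qquad\Y_g(f)=\int\Big(\frac{4(n-1)}{n-2}|\nabla f|^2+Rf^2\Big)dv_g .
\]
For a closed manifold, the Yamabe invariant is $\sigma(M)=\sup_gY(M,g)$. It is classical that $\sigma(M)\leq Y_n$, where $Y_n=\sigma(\Sp^n)=Y(\Sp^n)=\frac{4(n-1)}{n-2}S_n$. Since $\Y_g=\frac{4(n-1)}{n-2}\Q_n$, Theorem~\ref{thm-main} with $m=d=n$ takes the following form.

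\begin{cor}[Yamabe constant and entropy]\label{cor-yam}
If $n\geq3$ and $\nu(M,g)>-\infty$, then
\begin{equation}\label{eq-yamabe}
Y(M,g)\geq e^{2W_n/n}\,Y_n\geq e^{2\nu(M,g)/n}\,Y_n .
\end{equation}
\end{cor}

For example, on a complete gradient shrinking Ricci soliton, $e^\nu$ is the Gaussian density~\cite{LW20}. There~\eqref{eq-yamabe} gives the Sobolev inequality with the optimal universal constant, attained by the flat soliton.

We shall need the entropy of a closed Einstein manifold $F$ of dimension $b\geq2$ with $R>0$. The entropy-energy inequality~\cite[Sec.~6.8]{BGL14} states that, when $\int f^2dv=1$,
\[
\int f^2\log f^2dv\leq\frac b2\log\Big(1+\frac4R\int|\nabla f|^2dv\Big)-\log\mathrm{Vol}(F),
\]
with equality for constant $f$. Comparing with~\eqref{eq-lsi-theta},
\[
e^{\nu(F)}=\Big(\frac R{2\pi eb}\Big)^{b/2}\mathrm{Vol}(F).
\]
For $\CP^2$ we have $R=24$ and volume $\pi^2/2$. For $\HP^2$ we have $R=128$ and volume $\pi^4/120$. Hence
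\begin{equation}\label{eq-values}
e^{\nu(\Sp^2)}=\frac2e,\qquad e^{\nu(\CP^2)}=\frac9{2e^2}>0.6,\qquad e^{\nu(\HP^2)}=\frac{(8/e)^4}{120}>0.6 .
\end{equation}
For $\Sp^b$, with $x=(b-1)/2$, the formula gives $2\sqrt\pi\,(x/e)^{x+1/2}/\Gamma(x+1)$. By Stirling's bounds,
\begin{equation}\label{eq-stirling}
0.78<\sqrt{2/e}\;e^{-1/12}\leq e^{\nu(\Sp^b)}\leq\sqrt{2/e},\qquad b\geq3 .
\end{equation}

We also use the usual tensorization property
\begin{equation}\label{eq-tensor}
w_{F\times\R^l}(\tau)\geq w_F(\tau).
\end{equation}
To prove it, apply~\eqref{eq-hom} on each fiber $F\times\{x\}$ and integrate in $x$. Then add~\eqref{eq-hom} in $\R^l$ for $u(x)=\|f(\cdot,x)\|_{L^2(F)}$, and use $|\nabla u|^2\leq\int_F|\nabla_xf|^2$.

\subsection{Localization and fiber bundles}

The next lemma is a standard partition of unity argument, in the form that we need.

\begin{lemma}[Localization]\label{lem-loc}
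Let $(N,g)$ be a closed manifold of dimension $n\geq3$, and $\omega$ a positive continuous function on $N$. Let $K\geq1$, $Y_0>0$ and $0<\eps<1$. Let $\chi_i$ be finitely many Lipschitz functions with $\sum\chi_i^2=1$ and $\sum|\nabla\chi_i|^2\leq\eps\omega$. Assume that a neighborhood $U_i$ of the support of $\chi_i$ carries a metric $g_i$ such that
\begin{enumerate}
\item[(i)] $(1+\eps)^{-1}g_i\leq g\leq(1+\eps)g_i$, $\ |R_g-R_{g_i}|\leq\eps\omega$ and $|R_{g_i}|\leq K\omega$;
\item[(ii)] $Y(U_i,g_i)\geq Y_0$, and $\int\omega f^2dv_{g_i}\leq K\,\Y_{g_i}(f)$ for $f$ compactly supported in $U_i$.
\end{enumerate}
Then $Y(N,g)\geq(1-C\eps)Y_0$ whenever $C\eps<1$, where $C$ depends only on $n$ and $K$.
\end{lemma}

\begin{preuve}
For $f$ supported in $U_i$, the assumptions give $\int(|\nabla f|^2+\omega f^2)dv_{g_i}\leq C\Y_{g_i}(f)$. Therefore $\Y_g(f)\geq(1-C\eps)\Y_{g_i}(f)$. For an arbitrary $f$ we deduce, with constants that change from line to line,
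\begin{align*}
\Y_g(f)&=\sum_i\Y_g(\chi_if)-\frac{4(n-1)}{n-2}\int\sum_i|\nabla\chi_i|^2f^2dv_g\\
&\geq(1-C\eps)\sum_i\Y_{g_i}(\chi_if)\geq(1-C\eps)Y_0\sum_i\|\chi_if\|^2_{2n/(n-2)} .
\end{align*}
The last sum is at least $\|f\|^2_{2n/(n-2)}$, by the triangle inequality in $L^{n/(n-2)}$.
\end{preuve}

\begin{lemma}[Fiber bundles]\label{lem-bundle}
Let $F$ be a closed Einstein manifold with $R>0$. Let $N$, of dimension $n\geq3$, be the total space of an $F$-bundle over a closed manifold of dimension $l$, whose structure group acts by isometries. Then $\sigma(N)\geq Y(F\times\R^l)$.
\end{lemma}

\begin{preuve}
Choose a connection, and give $N$ the associated metric, with the metric of the base multiplied by $t^2$. Fix $L>0$. Over the balls of radius $L$ of the rescaled base, this metric converges in $C^2$ to that of $F\times\R^l$ as $t\to\infty$, uniformly in the center of the ball. For large $t$, the base has a partition $\sum\chi_i^2=1$ subordinate to such balls with $\sum|\nabla\chi_i|^2\leq C_l/L^2$. Apply Lemma~\ref{lem-loc} with $\omega=1$, and let $t\to\infty$ and then $L\to\infty$.
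\end{preuve}

This is the adiabatic limit of~\cite{AFP07}, where products are treated.

\subsection{Sphere bundles in dimension four}

For $\Sp^2\times\R^2$, the second bound in~\eqref{eq-yamabe} gives the ratio $\sqrt{2/e}=0.857\ldots$, which is slightly less than $\sqrt3/2=0.866\ldots$ The first bound does better.

\begin{theo}[Sphere bundles over surfaces]\label{thm-4}
We have $Y(\Sp^2\times\R^2)>0.9\,Y_4$. Consequently, if $N$ is the total space of an $\Sp^2$-bundle with structure group $O(3)$ over a closed surface, then
\[
\sigma(N)>0.9\,Y_4>\sigma(\CP^2).
\]
This applies to $\Sp^2\times\Sp^2$ and to $\CP^2\#\overline{\CP}{}^2$.
\end{theo}

\begin{preuve}
We first bound the profile of $\Sp^2$, where $V=1/2$. The logarithmic Sobolev inequality on the sphere~\cite[Thm.~5.7.4]{BGL14} reads $\int f^2\log f^2dv\leq\int|\nabla f|^2dv-\log4\pi$ when $\int f^2dv=1$. It gives
\[
w_{\Sp^2}(\tau)\geq2\tau-\log\tau-2,\qquad\tau\geq1/4 .
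\]
Along a Ricci flow $g_t$ on a closed manifold, $t\mapsto w_{g_t}(\tau-t)$ is nondecreasing~\cite[Sec.~3]{Per02}. For the flow $g_t=(1-2t)g_0$ on $\Sp^2$ and $\tau=1/4$, this gives $w_{\Sp^2}\big(\frac{1/4-t}{1-2t}\big)\geq w_{\Sp^2}(1/4)$ for $0\leq t<1/4$. Hence $w_{\Sp^2}\geq w_{\Sp^2}(1/4)$ on $(0,1/4]$. With~\eqref{eq-tensor} and $z=\log(2\tau)$, we obtain
\[
w_{\Sp^2\times\R^2}(\tau)\geq\log2-1+U(z),\qquad
U(z)=\begin{cases}e^z-1-z&\text{if }z\geq-\log2,\\ \log2-\frac12&\text{if }z\leq-\log2 .\end{cases}
\]
Here $m=d=4$ and $k=2$, so that $\gamma_{k-1}=e^{-s}ds$. We claim that every $C^1$ function $z(s)$ with $sz'<1$ satisfies
\begin{equation}\label{eq-claim}
I:=\int_0^\infty\big[H(sz')+U(z)\big]e^{-s}ds\geq\frac1{10}.
\end{equation}

Let $p=7/25$. The convex function $\xi\mapsto\xi-1-\log\xi-p(1-2/\xi)$ is smallest at $\xi=7/5$. Thus
\[
H(q)\geq pq+\kappa\quad\text{for all }q<1,\qquad\text{where }\ \kappa=\frac{13}{25}-\log\frac75=0.18352\ldots
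\]
Let $J=(-\log2,1)$, and let $\psi(z)$ be $p$ times the point of $\overline J$ nearest to $z$. Since $H\geq0$, we have $H(sz')\geq s(\psi\circ z)'+\kappa\mathbf 1_J(z)$ for almost every $s$. The function $\psi$ is bounded, so an integration by parts gives
\[
I\geq\int_0^\infty\big[\kappa\mathbf 1_J(z)+U(z)+(s-1)\psi(z)\big]e^{-s}ds .
\]
We bound the bracket from below for every value of $z$. Note that $\kappa\mathbf 1_J+U\geq\kappa$ everywhere, because $\log2-\frac12>\kappa$ and $e-2>\kappa$.
\begin{itemize}
\item If $s\geq1$, the bracket is at least $\kappa-(s-1)\,p\log2$.
\item If $s\leq1$, the bracket is at least $\kappa-\frac12p^2(1-s)^2$. For $z\leq0$ its last term is nonnegative. For $0<z<1$, use $U(z)\geq z^2/2$. For $z\geq1$, use $e-2-p>\kappa$.
\end{itemize}
Therefore
\[
I\geq\kappa-\frac{p\log2}e-\frac{p^2}2\Big(1-\frac2e\Big)>0.1835-0.0714-0.0104>\frac1{10},
\]
which is~\eqref{eq-claim}.

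It follows that $e^{W_4}\geq2e^{-0.9}>0.81$, and Corollary~\ref{cor-yam} gives $Y(\Sp^2\times\R^2)>0.9\,Y_4$. The rest follows from Lemma~\ref{lem-bundle} and from the value $\sigma(\CP^2)=12\sqrt2\,\pi=\frac{\sqrt3}2Y_4$ found in~\cite{LeB97}.
\end{preuve}

\section{The Yamabe invariant of simply connected manifolds}\label{sec-sc}

In this section we write
\[
\Lambda_n=(2/5)^{2/n}\,Y_n .
\]
We shall prove that a lower bound by $\Lambda_n$ survives surgeries of codimension at least three. The metrics that we use are necks in the manner of Gromov and Lawson~\cite{GL80}. A surgery formula with non-explicit constants is due to~\cite{ADH13a}. The new ingredient is an estimate of the necks which is uniform in the dimension.

\subsection{The model necks}

Let $b\geq2$, $j\geq0$ and $n=j+1+b$. For a smooth positive function $\varphi$ on an open interval $I$, let $M_\varphi$ be $\R^j\times I\times\Sp^b$ with the metric $dx^2+dr^2+\varphi(r)^2g_{\Sp^b}$. Its scalar curvature is
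\begin{equation}\label{eq-scal}
R=b(b-1)\frac{1-\varphi'^2}{\varphi^2}-2b\frac{\varphi''}\varphi .
\end{equation}
Define $c_b\in(0,1)$ by $c_2^2=2/5$ and $c_b^2=1-1/b$ for $b\geq3$. Note that $(1-1/b)^{b/2}\geq(2/3)^{3/2}>0.54$ for $b\geq3$.

\begin{lemma}[Yamabe constant of the necks]\label{lem-neck}
Assume one of the following:
\begin{enumerate}
\item[(a)] $I=(0,\infty)$ and $\varphi(r)=cr$ with $c_b\leq c\leq1$;
\item[(b)] $|\varphi'|\leq c_b$ on $I$.
\end{enumerate}
Then $Y(M_\varphi)\geq\Lambda_n$. Moreover $\int\varphi^{-2}f^2dv\leq K\Y(f)$ for all $f\in\A$, where $K$ depends only on $b$.
\end{lemma}

\begin{preuve}
In case (a) we have $R\geq0$. The metric is at most the Euclidean one, and its volume measure is $c^b$ times the Lebesgue measure. Thus~\eqref{eq-sob} gives $Y(M_\varphi)\geq c^{2b/n}Y_n$, and $c^b\geq2/5$. The second claim follows from Hardy's inequality $\int(\partial_rf)^2r^bdr\geq\frac{(b-1)^2}4\int f^2r^{b-2}dr$.

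In case (b), let $\tilde f=\varphi^{b/2}f$, and let $d\theta$ be the volume measure of $\Sp^b$. An integration by parts in $r$ produces the potential
\[
\frac{(\varphi^{b/2})''}{\varphi^{b/2}}=\frac b2\,\frac{\varphi''}\varphi+\frac{b(b-2)}4\,\frac{\varphi'^2}{\varphi^2}.
\]
When we add $R/4$ from~\eqref{eq-scal}, the terms in $\varphi''$ cancel, and
\[
\Q(f)=\int\Big[|\nabla_{x,r}\tilde f|^2+\frac1{\varphi^2}\Big(|\nabla_\theta\tilde f|^2+\frac{b(b-1)-b\varphi'^2}4\,\tilde f^2\Big)\Big]dx\,dr\,d\theta .
\]
Let $\eta=1-c_b^2/(b-1)\in(0,1)$. Let $\Q_{x,r}$ be the form $\Q$ of the slice $\{(x,r)\}\times\Sp^b$, which is a round sphere of radius $\varphi(r)$, and let $u(x,r)$ be the $L^2$ norm of $f$ on this slice. Then $u^2=\int\tilde f^2d\theta$, and the formula above gives
\begin{equation}\label{eq-slices}
\Q(f)\geq\int|\nabla u|^2dx\,dr+\eta\int\Q_{x,r}(f)\,dx\,dr .
\end{equation}
In particular $\Y(f)\geq4\Q(f)\geq\eta\,b(b-1)\int\varphi^{-2}f^2dv$, which is the second claim.

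Now apply~\eqref{eq-hom} on each slice at the scale $\eta\tau$, where the profile is at least $\nu(\Sp^b)$. Apply it also to $u$ in $\R^{j+1}$ at the scale $\tau$. Adding up and using~\eqref{eq-slices}, we get
\[
\nu(M_\varphi)\geq\nu(\Sp^b)+\frac b2\log\eta .
\]
For $b=2$ this gives $e^\nu\geq\frac2e\cdot\frac35>\frac25$. For $b\geq3$ we have $\eta=1-1/b$, and~\eqref{eq-stirling} gives $e^\nu\geq0.78\cdot0.54>\frac25$. Corollary~\ref{cor-yam} concludes the proof.
\end{preuve}

\subsection{Surgery}

\begin{theo}[Surgery with an explicit constant]\label{thm-surgery}
Let $M$ be a closed manifold of dimension $n\geq3$, not necessarily connected, with $\sigma(M)>0$. If $N$ is obtained from $M$ by a surgery of codimension at least three, then
\[
\sigma(N)\geq\min\big(\sigma(M),\Lambda_n\big).
\]
\end{theo}

\begin{preuve}
Let $g$ be a metric with $Y(M,g)>0$. The surgery is done along a framed sphere $S$ of dimension $j$ and codimension $b+1\geq3$. Let $g_S$ be the metric induced on $S$. After an isotopy, the tubular neighborhood is given by the normal exponential map of an orthonormal frame, with some radius $r_0$. Let $r$ be the distance to $S$ in this tube, extended by $r_0$ outside. Since $Y(M,g)>0$, the form $\Y_g$ controls the $H^1$ norm. Hardy's inequality in codimension at least three then gives
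\begin{equation}\label{eq-hardy}
\int r^{-2}f^2dv_g\leq K\,\Y_g(f).
\end{equation}
Fix a small $\eps>0$. Below, $K$ and $C$ do not depend on $\eps$, and $\rho>0$ will be taken small depending on $\eps$.

\smallskip
{\it The metric near $S$.} The difference between $g$ and the product metric $g_S+dr^2+r^2g_{\Sp^b}$ is a smooth tensor which vanishes on $S$. With a cut-off function at scale $\rho$, we build a metric $g'$ which equals the product metric for $r\leq\rho$ and equals $g$ for $r\geq2\rho$. It satisfies $|g'-g|\leq C\rho$. On $\{r\leq2\rho\}$ it also satisfies $|R_{g'}-R_g|\leq C/\rho\leq4C\rho\,r^{-2}$.

\smallskip
{\it The neck.} Let $r_2=\rho e^{-2/\eps}$. Choose $r_1<r_2$ and a smooth function $c:(0,\infty)\to[c_b,1]$ such that
\[
c=1\ \text{ for }r\geq r_2,\qquad c=c_b\ \text{ for }r\leq r_1,\qquad|rc'|+|r^2c''|\leq\eps^2 .
\]
This is possible when $r_1/r_2$ is small enough. Fix once and for all a smooth convex function $\Psi>0$ on $\R$, constant on $(-\infty,0]$ and equal to $c_bt$ for $t\geq1$. With $\delta=r_1e^{-2/\eps}$, set
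\[
\varphi(r)=r\,c(r)\ \text{ for }r\geq\delta,\qquad\varphi(r)=\delta\Psi(r/\delta)\ \text{ for }r\leq\delta .
\]
On $(-\infty,r_1]$ we have $0\leq\varphi'\leq c_b$ and $|\varphi\varphi''|\leq K$.

Let $X$ be a disc of dimension $j+1$ with a fixed metric $g_X$, which has a collar isometric to $S\times[-1,r_0]$, the boundary being $\{r=r_0\}$. Extend $\varphi$ by a constant to the rest of $X$. We obtain $N$ by replacing the part $\{r\leq\rho\}$ of $M$ by $(X\setminus\{r>\rho\})\times\Sp^b$. On this inserted piece we use the metric $g_X+\varphi^2g_{\Sp^b}$, and on the rest we keep $g'$. The result is a smooth metric $g_N$. Let $\omega=\varphi^{-2}$ on the inserted piece and $\omega=r^{-2}$ on the rest. On the inserted piece, $\omega\geq\rho^{-2}$.

\smallskip
{\it The partition of unity.} Choose functions $\zeta_0,\dots,\zeta_L$ of $r$, constant for $r\leq\delta$ and for $r\geq\rho$, with $\sum\zeta_i^2=1$ and $\sum|r\zeta_i'|^2\leq C\eps^2$. We can arrange that $\zeta_0$ is supported in $\{r>r_2\}$, that $\zeta_L$ is supported in $\{r<r_1\}$ (the interior part of $X$ included), and that each other $\zeta_i$ is supported in an interval of $(\delta,\rho)$ whose length in the variable $\log r$ is at most $2/\eps$.

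Next, cover $X$ by finitely many open sets on each of which $g_X$ is within a factor $1+\eps$ of a flat metric isometric to a subset of $\R^{j+1}$. We take those which meet $\{r\geq0\}$ of the form $O\times(-1,r_0]$ with $O\subset S$, and the flat metric there of the form $dx^2+dr^2$. Multiply each $\zeta_i$, $i\geq1$, by the functions of a quadratic partition of unity subordinate to this cover. This cover and its partition depend on $\eps$ but not on $\rho$. When $\rho$ is small, the squared gradients of the partition and the scalar curvature of $g_X$ are therefore at most $\eps\omega$ on the inserted piece. We get functions $\chi_i$ on $N$ with $\sum\chi_i^2=1$ and $\sum|\nabla\chi_i|^2\leq C\eps\omega$.

\smallskip
{\it The local models.} There are three kinds of supports.
\begin{itemize}
\item On the support of $\zeta_0$ we have $g_N=g'$ and $\omega=r^{-2}$. We compare with $g$, and use~\eqref{eq-hardy}.
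\item On the support of $\zeta_i$, $0<i<L$, the function $c$ varies by at most $2\eps$. We compare with the model (a) of Lemma~\ref{lem-neck}, for one of the values taken by $c$. By~\eqref{eq-scal}, the scalar curvatures differ by at most $C\eps\omega$.
\item On the support of $\zeta_L$ we replace $g_X$ by the flat metric. This gives an open subset of a model (b).
\end{itemize}
For small $\rho$, the assumptions of Lemma~\ref{lem-loc} hold in each case, with $C\eps$ in place of $\eps$ and with a constant $K$ independent of $\eps$. Hence
\[
Y(N,g_N)\geq(1-C\eps)\min\big(Y(M,g),\Lambda_n\big).
\]
Let $\eps\to0$, and take the supremum over $g$.
\end{preuve}

\subsection{The lower bound in every dimension}

We use the following results of bordism theory. Here $M$ is closed and simply connected, of dimension $n\geq5$, and $\alpha$ denotes the $KO$-valued index of the Dirac operator.

\begin{enumerate}
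\item[(T1)] Let $M_0$ be closed and nonempty. If $M$ is spin and spin bordant to $M_0$, or if $M$ is not spin and is oriented bordant to $M_0$, then $M$ is obtained from $M_0$ by finitely many surgeries of codimension at least three~\cite{GL80}.
\item[(T2)] Every spin bordism class with $\alpha=0$ is represented by the total space of an $\HP^2$-bundle whose structure group acts by isometries~\cite{Sto92,KS93}.
\item[(T3)] Every oriented bordism class of positive dimension is represented by a disjoint union of total spaces of $\CP^2$-bundles whose structure group acts by isometries~\cite{Fuh22}.
\item[(T4)] If $M$ is spin and $\alpha(M)\neq0$, then $M$ has no metric of positive scalar curvature~\cite{Hit74}, and $\sigma(M)=0$~\cite{Pet00}.
\end{enumerate}
In (T2) and (T3), the zero class may be represented by the empty manifold.

\begin{theo}[Simply connected manifolds]\label{thm-sc}
Let $M$ be a closed simply connected manifold of dimension $n\geq5$. If $M$ is spin with $\alpha(M)\neq0$, then $\sigma(M)=0$. In all other cases,
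\[
(2/5)^{2/n}\,\sigma(\Sp^n)\leq\sigma(M)\leq\sigma(\Sp^n).
\]
\end{theo}

\begin{preuve}
The first claim is (T4). In the other cases, (T2) or (T3) provides a manifold $M_0$ as in (T1), which is the disjoint union of $\Sp^n$ and of total spaces of $\HP^2$-bundles or $\CP^2$-bundles. By Lemma~\ref{lem-bundle}, Corollary~\ref{cor-yam}, \eqref{eq-tensor} and~\eqref{eq-values}, each of these has a Yamabe invariant at least $0.6^{2/n}Y_n>\Lambda_n$. When the Yamabe constants of the components are positive, that of a disjoint union is the smallest of them. Hence $\sigma(M_0)\geq\Lambda_n$. By (T1) and Theorem~\ref{thm-surgery}, $\sigma(M)\geq\Lambda_n$.
\end{preuve}

\bigskip

\noindent{\bf Conclusion:} With optimal constants, the logarithmic Sobolev inequality is the strongest member of the family $GN_m$. Every space on which it is known, by tensorization or by a linear semigroup, inherits the corresponding Sobolev inequality. In conformal geometry this determines $\sigma(M)^{n/2}$ within a factor $5/2$, for all closed simply connected manifolds in all dimensions $n\geq5$. We do not claim that the constants $2/5$ and $0.9$ are optimal.

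\end{document}
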